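\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\embed{\hookrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Bernstein numbers and mixed smoothness]{Bernstein numbers of the limiting embedding with mixed smoothness and the discrepancy of boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Functions on the $d$-dimensional cube with zero boundary values and an integrable
mixed derivative $\partial_1\cdots\partial_d u$ are continuous, but the embedding
is not compact. We prove that, for every $d\ge2$, its Bernstein numbers are of
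order $n^{-1}(\log n)^{d-1/2}$ and its Isomorphism numbers are of order
$n^{-1}(\log n)^{d-1}$. In particular the embedding is finitely strictly
singular. Exact orders are also found for all higher integer smoothness and for
derivatives in $L^p$, $1\le p\le2$. As a consequence we obtain a sharp zigzag
theorem for boxes. The construction behind the lower estimate also shows that
Nikolov's bound $O((\log n)^{d-1/2})$ in Tusn\'ady's problem is attained in every
dimension $d\ge2$.
\end{abstract}

\maketitle

\section{introduction and main results}

Our subject is the size of the Bernstein numbers of Sobolev embeddings with
dominating mixed smoothness when the target carries the uniform norm. These
numbers tell how much oscillation must occur in every subspace of a given
dimension. They may tend to zero even when the embedding is not compact, and the
embedding is then called finitely strictly singular.

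We first recall what is known. Let $Q=(0,1)^d$, $D=\partial_1\cdots\partial_d$
and $r\in\N$. We write $S_0^rL^p(Q)$ for the space of functions whose extension
by zero satisfies $D^ru\in L^p$, with the norm $\|D^ru\|_p$. Put
\begin{equation*}
	\lambda_n=\frac{\log^{d-1}(n+1)}{n}.
\end{equation*}
For $1<p\le q<\infty$, the Bernstein numbers of the classes of mixed smoothness
$r$ in $L^q$ are of order $\lambda_n^r$, see \cite{Gal91,Ngu16}. These results
rest on Littlewood--Paley theory, which fails for $p=1$ and for $q=\infty$. Both
endpoints occur in the limiting embedding
\begin{equation}\label{limit}
	S_0^1L^1(Q)\embed C(Q).
\end{equation}
Its domain norm is the Vitali variation. The embedding is not compact, because
the dilations $u(kx)$ preserve both norms.

For $d=1$, Lang and Musil \cite{LM19} proved that the Bernstein and Isomorphism
numbers of \eqref{limit} both equal $1/(2n)$. For $d\ge2$ they treated the
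isotropic limiting embedding, where the two sequences again have the same order.
To our knowledge, the order of neither sequence has been determined for
\eqref{limit} in any dimension $d\ge2$. Our main result does this.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $r\in\N$ and $1\le p\le2$. Then, for every $n\in\N$,
\begin{equation}\label{bern}
	b_n\bigl(S_0^rL^p(Q)\embed C(Q)\bigr)\asymp\lambda_n^r\sqrt{\log(n+1)}
\end{equation}
and
\begin{equation}\label{iso}
	i_n\bigl(S_0^rL^p(Q)\embed C(Q)\bigr)\asymp\lambda_n^r .
\end{equation}
\end{theorem}

The definitions are given in Section~\ref{sec:back}. Throughout the paper, the
constants $c$, $C$ and those implied by ``$\asymp$'' depend only on $d$ and $r$.

Thus \eqref{limit} is finitely strictly singular, and its two sequences differ by
an unbounded factor. Upper estimates for Bernstein numbers in the uniform norm
are usually derived from entropy numbers or widths, such as those in
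\cite{Bel98,DTU18}. For \eqref{limit} these quantities do not tend to zero, so a
different argument is needed.

The factor $\sqrt{\log n}$ is known from the small ball problem. For $d=2$ it is
due to Talagrand \cite{Tal94}, and Temlyakov \cite{Tem96} established it for
Kolmogorov widths. Lower estimates with this factor for entropy numbers and
Kolmogorov widths appear in the recent note of Malykhin and Temlyakov
\cite{MT26}. The lower estimate in \eqref{bern} is the counterpart of those
results for subspaces, and we do not claim the phenomenon itself as new. We give
a short direct proof of it. For $p>2$ the upper estimates in
Theorem~\ref{thm:main} remain valid, but we do not determine the order of $b_n$.

By the Zigzag Theorem \cite{CFP09}, an $n$-dimensional space of functions on an
interval contains a function of norm one whose variation is at least of order
$n$. Theorem~\ref{thm:main} gives the sharp analogue for boxes. Let $\Delta_Ru$
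be the alternating sum of the values of $u$ at the vertices of a box $R$. All our
boxes are parallel to the axes.

\begin{corollary}\label{cor:zigzag}
Let $d\ge2$ and let $E$ be an $n$-dimensional subspace of $C(Q)$ whose elements
vanish on $\partial Q$. Then there are $u\in E$ with $\|u\|_\infty=1$ and
non-overlapping boxes $R_j$ in $\overline Q$ such that
\begin{equation*}
	\sum_j|\Delta_{R_j}u|\ge\frac{c\,n}{\log^{d-1/2}(n+1)} .
\end{equation*}
For every $n$, this is best possible up to the value of $c$.
\end{corollary}

The same exponent governs a combinatorial question. Let $\disc_d(n)$ be the least
number such that every set of at most $n$ points in $\R^d$ can be given signs
$\pm1$ whose sum over each box is at most $\disc_d(n)$ in absolute value.
Tusn\'ady's problem asks for its order. Nikolov \cite{Nik17} proved that
$\disc_d(n)\le C\log^{d-1/2}(n+1)$. Matou\v sek, Nikolov and Talwar \cite{MNT20}
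proved the lower bound $c\log^{d-1}n$.

\begin{theorem}\label{thm:disc}
For every $d\ge2$ we have $\disc_d(n)\asymp\log^{d-1/2}(n+1)$.
\end{theorem}

We know of no reference for this lower bound in general dimension. In view of the
recent progress on the small ball problem it may have been found independently,
in particular for $d=2$.

We now describe the method. It resembles that of \cite{LM19} in carrying a
one-dimensional estimate to the cube along a linear order whose intervals are the
relevant sets. There the order comes from the Hilbert curve. Here the relevant
sets are boxes, and no single order makes all of them intervals. We therefore use
about $\log^{d-1}n$ orders at once, and we adapt them to the subspace under
consideration through a change of density. The splitting of a box into intervals
of several orders is a device from discrepancy theory \cite{Boh90}. This leads to
the following proposition, in which $\chi_x$ is the characteristic function of
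$(0,x)=\prod_i(0,x_i)$.

\begin{proposition}\label{prop:order}
Let $\rho$ be a probability density on $Q$ and let $n\in\N$. There is a subspace
$F$ of $L^2(\rho)$ with $\dim F\le n$ such that
\begin{equation*}
	\dist_{L^2(\rho)}(\chi_x,F)\le C\sqrt n\,\lambda_n
	\quad\text{for every $x\in\overline Q$.}
\end{equation*}
The constant does not depend on $\rho$.
\end{proposition}

The Zigzag Theorem handles one order at a time. In its place we use a random
element of the subspace which annihilates $F$, and which therefore oscillates
along all the orders simultaneously. For the lower estimates we test against a
Gaussian exponential. This is Kahane's multiplicative chaos \cite{Kah85}, used in
the role that Riesz products play in the plane \cite{Hal81,Tem96}.

Section~\ref{sec:back} lists the definitions and the classical theorems that we
use. Proposition~\ref{prop:order} is proved in Section~\ref{sec:pre}.
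Sections~\ref{sec:upper} and~\ref{sec:lower} contain the upper and the lower
estimates in Theorem~\ref{thm:main}, and Section~\ref{sec:disc} contains the
proof of Theorem~\ref{thm:disc}.

\section{background material}\label{sec:back}

\subsection{The $s$-numbers}
All spaces are real. The Bernstein and Isomorphism numbers of a bounded operator
$T\colon X\to Y$ are
\begin{equation*}
	b_n(T)=\sup_{\substack{E\subseteq X\\ \dim E\ge n}}\
		\inf_{\substack{u\in E\\ \|u\|=1}}\|Tu\|,
	\qquad
	i_n(T)=\sup\|A\|^{-1}\|B\|^{-1}.
\end{equation*}
The second supremum runs over Banach spaces $E$ with $\dim E\ge n$ and operators
$B\colon E\to X$, $A\colon Y\to E$ for which $ATB$ is the identity. Both
sequences are non-increasing and satisfy
$s_n(T_1TT_2)\le\|T_1\|s_n(T)\|T_2\|$.

\subsection{Function spaces}
The space $C(Q)$ consists of the continuous functions on $\overline Q$. Let
$Vg(x)=\int_{(0,x)}g$. Convolution with the fundamental solution of $D^r$
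supported in the positive orthant shows that $u=V^rD^ru$ for
$u\in S_0^rL^1(Q)$.

We need Lewis' change of density \cite{Lew78}. For every $N$-dimensional subspace
of $L^1(Q)$ there are a probability density $\rho$ and orthonormal functions
$h_1,\dots,h_N\in L^2(\rho)$ such that the functions $h_j\rho$ span the subspace
and
\begin{equation}\label{lewis}
	\sum_{j=1}^Nh_j^2=N\quad\text{$\rho$-a.e.}
\end{equation}
We also need Grothendieck's inequality \cite[Theorem~1.f.14]{LT79}. Every bounded
operator $T\colon C(Q)\to L^1(Q)$ satisfies, with an absolute constant $K_G$,
\begin{equation}\label{groth}
	\Bigl\|\Bigl(\sum_j|Tu_j|^2\Bigr)^{1/2}\Bigr\|_1
	\le K_G\|T\|\,\Bigl\|\Bigl(\sum_j|u_j|^2\Bigr)^{1/2}\Bigr\|_\infty .
\end{equation}

\subsection{Gaussian processes}
We write $|\cdot|$ for the Euclidean norm, $\gamma=(\gamma_j)$ for a standard
Gaussian vector, and $w(T)=\E\sup_{a\in T}\langle\gamma,a\rangle$ for the
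Gaussian width of a set $T$. The first three facts below can be found in
\cite{Pis89}.
\begin{enumerate}[(G1)]
\item (Dudley) If a centred Gaussian process $G_x$ vanishes at some $x$, then
$\E\sup_x|G_x|\le C\int_0^\infty\sqrt{\log\mathcal N(s)}\,ds$. Here
$\mathcal N(s)$ is the least number of balls of radius $s$ in the metric
$(\E|G_x-G_y|^2)^{1/2}$ which cover the index set.
\item (Sudakov--Fernique) If two centred Gaussian processes satisfy
$\E|G_x-G_y|^2\ge\E|G'_x-G'_y|^2$ for all $x,y$, then
$\E\sup G_x\ge\E\sup G'_x$.
\item (Urysohn) A convex body $T\subseteq\R^k$ satisfies
$w(T)\ge ck\vol(T)^{1/k}$, with an absolute constant $c>0$.
\item (Gordon) If $N\ge2$ and $T$ is a closed subset of the unit sphere of $\R^N$
with $w(T)\le\sqrt N/3$, then some subspace of dimension at least $N/2$ does not
meet $T$.
\end{enumerate}
To obtain (G4), take a $k\times N$ standard Gaussian matrix $\Gamma$ with
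$k=\lfloor N/2\rfloor$. Gordon's inequality \cite{Gor88} gives
$\E\min_{a\in T}|\Gamma a|\ge k/\sqrt{k+1}-w(T)>0$, so the kernel of some
realization of $\Gamma$ misses $T$.

\subsection{Rounding}
Suppose that a set system on $n$ points has discrepancy at most $\delta$ on every
subset of these points. By a theorem of Lov\'asz, Spencer and Vesztergombi
\cite{LSV86}, for each $y\in[-1,1]^n$ there is $s\in\{-1,1\}^n$ such that
\begin{equation}\label{lsv}
	\Bigl|\sum_{j\in S}(y_j-s_j)\Bigr|\le2\delta
	\quad\text{for every set $S$ of the system.}
\end{equation}

\section{Preliminaries}\label{sec:pre}

We identify a probability density $\rho$ with the measure that it defines, and we
set $\xi_i(x)=\rho\{t:t_i<x_i\}$. Under $\rho$, each $\xi_i$ is uniformly
distributed on $[0,1]$. Moreover, up to a $\rho$-null set,
\begin{equation}\label{quant}
	(0,x)=\{t\in Q:\xi_i(t)<\xi_i(x)\text{ for all $i$}\}.
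\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Let $m$ be the least integer with $2^m>n$ and put $k=\lfloor n/m^{d-1}\rfloor$.
If $k=0$, then $n$ is bounded and we take $F=\{0\}$. Assume that $k\ge1$.

For each $\mathbf j\in\{1,\dots,m\}^{d-1}$ we define an order. A column of type
$\mathbf j$ is a set
\begin{equation*}
	\{t\in Q:\xi_i(t)\in I_i\text{ for $1\le i\le d-1$}\},
\end{equation*}
where $I_i\subseteq[0,1)$ is a half-open dyadic interval of length $2^{-j_i}$. Up
to a null set, these columns partition $Q$. Number them, and put
$\eta_{\mathbf j}=l+\xi_d$ on the $l$-th column. The order given by
$\eta_{\mathbf j}$ runs through the columns one after another, each from bottom
to top. The distribution of $\eta_{\mathbf j}$ has no atoms, so $Q$ splits into
$k$ consecutive intervals of this order, each of measure $1/k$. We call them
blocks. Let $F$ be spanned by the characteristic functions of the blocks of all
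types. Then $\dim F\le km^{d-1}\le n$.

Fix $x$. Apart from a piece of length at most $2^{-m}$, the interval
$[0,\xi_i(x))$ is a disjoint union of dyadic intervals with distinct lengths among
$2^{-1},\dots,2^{-m}$. We apply this for $i\le d-1$ in \eqref{quant}. Apart from
a set of measure at most $(d-1)2^{-m}$, the box $(0,x)$ is then a disjoint union
of sets
\begin{equation*}
	K\cap\{\xi_d<\xi_d(x)\},
\end{equation*}
where $K$ is a column and each type occurs at most once. Each such set is an
interval of the corresponding order. Hence the blocks of that type which lie
inside it cover all of it except for measure at most $2/k$.

Thus $(0,x)$ contains a disjoint union $B$ of blocks with
\begin{equation*}
	\rho\bigl((0,x)\setminus B\bigr)\le(d-1)2^{-m}+\frac{2m^{d-1}}{k}
	\le Cn\lambda_n^2 .
\end{equation*}
The characteristic function of $B$ belongs to $F$, which proves the claim.
\end{proof}

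\begin{lemma}\label{lem:cons}
Let $\rho$, $n$ and $F$ be as in Proposition~\ref{prop:order}.
\begin{enumerate}[\rm(i)]
\item On a subspace of $L^2(\rho)$ of codimension at most $2n$ we have
$\|V(h\rho)\|_{L^2(Q)}\le C\lambda_n\|h\|_{L^2(\rho)}$.
\item Let $f_1,\dots,f_M\in F^\perp$ satisfy
$\|\sum_ja_jf_j\|_{L^2(\rho)}\le|a|$ for all $a\in\R^M$, and put
$u_j=V(f_j\rho)$. Then
\begin{equation*}
	\Bigl\|\Bigl(\sum_ju_j^2\Bigr)^{1/2}\Bigr\|_\infty\le C\sqrt n\,\lambda_n,
	\qquad
	\E\Bigl\|\sum_j\gamma_ju_j\Bigr\|_\infty\le C\lambda_n\sqrt{n\log(n+1)} .
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V(h\rho)(x)=\langle h,\chi_x\rangle_{L^2(\rho)}$. Let
$s_0=C\sqrt n\lambda_n$ be the bound in Proposition~\ref{prop:order}.

(i) As an operator from $F^\perp$ to $L^2(Q)$, the map $h\mapsto V(h\rho)$ has
squared Hilbert--Schmidt norm $\int_Q\dist(\chi_x,F)^2\,dx\le s_0^2$. So its
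$(n+1)$-st singular value is at most $s_0/\sqrt n$.

(ii) By duality, $\sum_j\langle f_j,f\rangle^2\le\dist(f,F)^2$ for every
$f\in L^2(\rho)$. The choice $f=\chi_x$ gives the first estimate. It also shows
that the process $G_x=\sum_j\gamma_ju_j(x)$, which vanishes at $x=0$, has
variance at most $s_0^2$. The choice $f=\chi_x-\chi_y$ gives
\begin{equation*}
	\E|G_x-G_y|^2\le\sum_{i=1}^d|\xi_i(x)-\xi_i(y)| .
\end{equation*}
Hence $\mathcal N(s)\le(1+d/s^2)^d$, and $\mathcal N(s)=1$ for $s>s_0$. By (G1),
\begin{equation*}
	\E\sup_x|G_x|\le Cs_0\sqrt{\log(2+1/s_0)} .
\end{equation*}
Since $s_0\ge cn^{-1/2}$, the second estimate follows.
\end{proof}

\section{Upper estimates}\label{sec:upper}

Both upper estimates come from one system of functions.

\begin{lemma}\label{lem:system}
Every subspace $E$ of $S_0^rL^1(Q)$ of dimension $4rn$ contains functions
$u_1,\dots,u_M$ such that
\begin{gather}
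	\Bigl\|\Bigl(\sum_j|D^ru_j|^2\Bigr)^{1/2}\Bigr\|_1\ge\sqrt n,\label{sys1}\\
	\Bigl\|\Bigl(\sum_ju_j^2\Bigr)^{1/2}\Bigr\|_\infty\le C\sqrt n\,\lambda_n^r,
		\label{sys2}\\
	\E\Bigl\|\sum_j\gamma_ju_j\Bigr\|_\infty\le C\lambda_n^r\sqrt{n\log(n+1)}.
		\label{sys3}
\end{gather}
\end{lemma}

\begin{proof}
Put $N=4rn$. Apply Lewis' theorem to $D^rE$, and let $H$ be the span of the
resulting functions $h_j\in L^2(\rho)$. We shall choose a subspace
$H_0\subseteq H$ of dimension $M\ge N/2$, take an orthonormal basis
$e_1,\dots,e_M$ of it, and set $u_j=V^r(e_j\rho)\in E$.

For any such choice, \eqref{lewis} gives $\sum_je_j^2\le N$. Therefore
\begin{equation*}
	\int_Q\Bigl(\sum_je_j^2\Bigr)^{1/2}\rho
	\ge\frac1{\sqrt N}\int_Q\sum_je_j^2\,\rho=\frac M{\sqrt N}\ge\sqrt n ,
\end{equation*}
which is \eqref{sys1}.

If $r=1$, take $H_0=H\cap F^\perp$. Then \eqref{sys2} and \eqref{sys3} are
Lemma~\ref{lem:cons}(ii).

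If $r\ge2$, apply Lemma~\ref{lem:cons}(i) once with the density $\rho$ and $r-2$
times with the density $1$. After at most $2n(r-1)$ linear conditions are imposed
on $h$, we have
\begin{equation*}
	\|V^{r-1}(h\rho)\|_{L^2(Q)}\le(C\lambda_n)^{r-1}\|h\|_{L^2(\rho)} .
\end{equation*}
At most $n$ further conditions make $V^{r-1}(h\rho)$ orthogonal to the space $F$
that belongs to the density $1$. Let $H_0$ be the subspace of $H$ defined by all
these conditions, of which there are at most $N/2$. Now apply
Lemma~\ref{lem:cons}(ii), with the density $1$, to the functions
$f_j=(C\lambda_n)^{1-r}V^{r-1}(e_j\rho)$.
\end{proof}

\begin{lemma}\label{lem:upper}
For every $n\in\N$, the embedding $S_0^rL^1(Q)\embed C(Q)$ satisfies
\begin{equation*}
	b_{4rn}\le C\lambda_n^r\sqrt{\log(n+1)}
	\quad\text{and}\quad
	i_{4rn}\le C\lambda_n^r .
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that $\|u\|_\infty\ge\alpha\|D^ru\|_1$ on a subspace of dimension $4rn$.
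Take the functions $u_j$ from Lemma~\ref{lem:system}. By \eqref{sys1},
\begin{equation*}
	\E\Bigl\|\sum_j\gamma_ju_j\Bigr\|_\infty
	\ge\alpha\,\E\Bigl\|\sum_j\gamma_jD^ru_j\Bigr\|_1
	\ge\alpha\sqrt{2n/\pi}.
\end{equation*}
Comparison with \eqref{sys3} proves the first estimate.

Next, let $B\colon E\to S_0^rL^1(Q)$ and $A\colon C(Q)\to E$ be such that $AB$ is
the identity and $\dim E\ge4rn$. The operator $T=D^rBA\colon C(Q)\to L^1(Q)$ has
norm at most $\|A\|\|B\|$, and $Tu=D^ru$ for $u\in B(E)$. Since $B$ is injective,
Lemma~\ref{lem:system} applies to a subspace of $B(E)$. By \eqref{sys1},
\eqref{groth} and \eqref{sys2},
\begin{equation*}
	\sqrt n\le C\|A\|\|B\|\sqrt n\,\lambda_n^r ,
\end{equation*}
which gives the second estimate.
\end{proof}

\section{Lower estimates}\label{sec:lower}

We begin with the test functions. Let $b=2^{r+1}$. Since $b>2r+1$, there is a
function $\phi$, supported in $[0,1)$ and constant on each interval
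$[j/b,(j+1)/b)$, which is orthogonal to the polynomials of degree at most $2r$
and has $\max|\phi|=1$. Let $\psi$ be its $r$-fold primitive starting from $0$.
Then $\psi$ is supported in $[0,1]$, it is a polynomial of degree at most $r$ on
each of these intervals, and it is orthogonal to all such polynomials. Also
$|\psi^{(j)}|\le1$ for $0\le j\le r$.

Fix $m\in\N$. Let $\mathcal R$ be the family of products of $b$-adic subintervals
of $[0,1)$ which have volume $b^{-m}$. Its cardinality is
\begin{equation}\label{card}
	N=b^m\binom{m+d-1}{d-1}\asymp b^m(m+1)^{d-1} .
\end{equation}
For $R\in\mathcal R$, let $\psi_R$ be the tensor product of the affine copies of
$\psi$ on the sides of $R$, and define $\phi_R$ in the same way. Then
$D^r\psi_R=b^{mr}\phi_R$.

Two distinct $b$-adic intervals are either disjoint or nested. In the second
case, the copy of $\psi$ or $\phi$ on the larger interval is a polynomial of
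degree at most $r$ on the smaller one. Hence both systems $(\psi_R)$ and
$(\phi_R)$ are orthogonal. For $a\in\R^N$ put $u_a=\sum_Ra_R\psi_R$. With
$\kappa=\|\psi\|_2^{2d}$ and $\omega=\kappa b^{-m}$, we obtain
\begin{equation}\label{norms}
	\|u_a\|_2=\sqrt\omega\,|a|,\qquad\|D^ru_a\|_2\le Cb^{mr}\|u_a\|_2 .
\end{equation}

Let $\nu(x,y)$ be the number of boxes of $\mathcal R$ that contain both $x$ and
$y$. For $0<\varepsilon\le1$ put
\begin{equation}\label{beta}
	\beta=\varepsilon(m+1)^{1-d/2}\le\varepsilon .
\end{equation}
The constants $C$ below do not depend on $\varepsilon$.

\begin{lemma}\label{lem:overlap}
Every dyadic box $J\subseteq[0,1)^d$ satisfies
\begin{equation*}
	\iint_{J\times J}\nu^2e^{\beta^2\nu}\le C|J|\max\{|J|,b^{-m}\} .
\end{equation*}
\end{lemma}

\begin{proof}
The box $J$ lies in a $b$-adic box of volume at most $b^d|J|$, so we may assume
that $J$ is $b$-adic. Let its sides have lengths $b^{-m_i}$, and put
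$m'=\sum_im_i$.

For $x,y\in J$ with $x_i\ne y_i$ for all $i$, let $b^{-m_i-k_i}$ be the length of
the smallest $b$-adic interval containing $x_i$ and $y_i$. Put $k=\sum_ik_i$ and
$k'=k+(m'-m)_+$. A box of $\mathcal R$ containing $x$ and $y$ is determined by
its side lengths $b^{-l_i}$. The integers $m_i+k_i-l_i$ are non-negative, and
their sum equals $m'+k-m\le k'$. The integers $l_i$ are non-negative with sum
$m$. Hence
\begin{equation*}
	\nu(x,y)\le\min\{k'+1,m+1\}^{d-1}\le(k'+1)(m+1)^{d-2} .
\end{equation*}
It follows that $\beta^2\nu\le k'+1$ and $\nu^2e^{\beta^2\nu}\le C3^{k'}$.

The pairs with given $k_1,\dots,k_d$ form a set of measure at most
$b^{-k}|J|^2$, and $b\ge4$. Summing over $k_1,\dots,k_d\ge0$, we bound the
integral by $C3^{(m'-m)_+}|J|^2$. Finally,
$3^{(m'-m)_+}\le\max\{1,b^{-m}/|J|\}$.
\end{proof}

Set $\Psi(x)=(\psi_R(x))_{R\in\mathcal R}$ and
$K(x,y)=\langle\Psi(x),\Psi(y)\rangle$. The functions $\psi_R$ are orthogonal,
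have mean zero and are bounded by $1$. Therefore
\begin{equation}\label{kernel}
	|K|\le\nu,\qquad\int_QK(x,x)\,dx=\omega N,\qquad
	\iint K=0,\qquad\iint K^2=\omega^2N .
\end{equation}

\begin{lemma}\label{lem:subspace}
There is a subspace of $\R^N$ of dimension at least $N/2$ on which
\begin{equation*}
	\|u_a\|_\infty\ge c\sqrt{m+1}\,\|u_a\|_2 .
\end{equation*}
\end{lemma}

\begin{proof}
Define a positive random function and a random vector by
\begin{equation*}
	W(x)=\exp\bigl(\beta\langle\gamma,\Psi(x)\rangle
		-\tfrac12\beta^2|\Psi(x)|^2\bigr),
	\qquad Y=\int_QW(x)\Psi(x)\,dx .
\end{equation*}
Gaussian integration gives
\begin{equation}\label{moments}
	\E W(x)=1,\qquad\E\,W(x)\gamma=\beta\Psi(x),\qquad
	\E\,W(x)W(y)=e^{\beta^2K(x,y)} .
\end{equation}
We claim that $Y$ is close to $\beta\omega\gamma$. By \eqref{kernel} and
\eqref{moments},
\begin{align*}
	\E|Y-\beta\omega\gamma|^2
	&=\iint Ke^{\beta^2K}-\beta^2\omega^2N
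	=\iint K\bigl(e^{\beta^2K}-1-\beta^2K\bigr)\\
	&\le\beta^4\iint\nu^3e^{\beta^2\nu}
	=\beta^4\sum_{R\in\mathcal R}\iint_{R\times R}\nu^2e^{\beta^2\nu} .
\end{align*}
By Lemma~\ref{lem:overlap}, this is at most $C\beta^4\omega^2N$. Since
$\beta\le\varepsilon$, we can fix $\varepsilon$, depending only on $d$ and $r$,
so that
\begin{equation*}
	\E|Y-\beta\omega\gamma|\le\tfrac16\beta\omega\sqrt N .
\end{equation*}

Let $T$ be the set of unit vectors $a$ with
$\|u_a\|_\infty\le\frac16\beta\omega\sqrt N$. Since
$\langle Y,a\rangle=\int_QWu_a$ and $W>0$, every $a\in T$ satisfies
\begin{equation*}
	\beta\omega\langle\gamma,a\rangle
	\le\tfrac16\beta\omega\sqrt N\int_QW+|Y-\beta\omega\gamma| .
\end{equation*}
Hence $T$ is empty or $w(T)\le\sqrt N/3$. By (G4), some subspace of dimension at
least $N/2$ misses $T$. On this subspace,
\begin{equation*}
	\|u_a\|_\infty\ge\tfrac16\beta\omega\sqrt N\,|a|
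	=\tfrac16\beta\sqrt{\omega N}\,\|u_a\|_2 .
\end{equation*}
By \eqref{card} and \eqref{beta}, $\beta\sqrt{\omega N}\asymp\sqrt{m+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $S_0^rL^2\embed S_0^rL^p\embed S_0^rL^1$, it is enough to prove the upper
estimates for $p=1$ and the lower estimates for $p=2$. The upper estimates follow
from Lemma~\ref{lem:upper} and monotonicity in $n$.

Given $n$, take the least $m\in\N$ with $N\ge2n$. Then $m+1\asymp\log(n+1)$ and
$b^{-m}\asymp\lambda_n$. The lower estimate in \eqref{bern} follows from
Lemma~\ref{lem:subspace} and \eqref{norms}.

For \eqref{iso}, let $E$ be the span of the functions $\psi_R$ with the norm of
$L^2(Q)$. Let $B\colon E\to S_0^rL^2(Q)$ be the inclusion and let
$A\colon C(Q)\to E$ be the orthogonal projection. Then $AB$ is the identity,
$\|A\|\le1$ and, by \eqref{norms}, $\|B\|\le Cb^{mr}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zigzag}]
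Divide $Q$ into congruent cubes $R_j$. Let $\Pi u$ be the function which agrees
with $u$ at their vertices and is affine in each variable on each $R_j$. Then
$\Pi u\in S_0^1L^1(Q)$ and $\|D\Pi u\|_1=\sum_j|\Delta_{R_j}u|$. The unit ball of
$E$ is equicontinuous, so $\|\Pi u\|_\infty\ge\frac12\|u\|_\infty$ on $E$ if the
cubes are small. The first assertion follows from \eqref{bern} with $r=p=1$,
applied to the $n$-dimensional space $\Pi E$.

Conversely, $\sum_j|\Delta_{R_j}u|\le\|Du\|_1$ for $u\in S_0^1L^1(Q)$ and any
non-overlapping boxes $R_j$. So the lower estimate in \eqref{bern} gives the
sharpness.
\end{proof}

\section{The discrepancy of boxes}\label{sec:disc}

We keep the notation of Section~\ref{sec:lower} with $r=2$, and put
$\sigma^2=\omega N\asymp(m+1)^{d-1}$. Let $V^*f(t)=\int_Q\chi_x(t)f(x)\,dx$. The
next lemma writes the random function $u_\gamma$, up to two errors, as a
combination of boxes with small total weight.

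\begin{lemma}\label{lem:repr}
Let $1\le M\le b^m$. There are a space $\mathcal H$ of step functions with
$\dim\mathcal H\le CN/M$ and random functions $f$, $v$ such that
\begin{equation*}
	u_\gamma-V^*f-v\in\mathcal H,\qquad
	\E\|f\|_1\le2\beta^{-1}b^m,\qquad
	\E\|v\|_2^2\le C\beta^2M^2\sigma^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Theta=(-1)^db^{-m}D\Psi$. Its $R$-th coordinate is supported in $R$ and
bounded by $1$, and $V^*\Theta=b^{-m}\Psi$. Put
\begin{equation*}
	W=\exp\bigl(\beta\langle\gamma,\Theta\rangle-\tfrac12\beta^2|\Theta|^2\bigr),
	\quad U=W-1-\beta\langle\gamma,\Theta\rangle,
	\quad f=\beta^{-1}b^m(W-1).
\end{equation*}
Then $\E\|f\|_1\le2\beta^{-1}b^m$ and $u_\gamma=V^*f-\beta^{-1}b^mV^*U$. With
$L(x,y)=\langle\Theta(x),\Theta(y)\rangle$, the computation in \eqref{moments}
gives
\begin{equation*}
	0\le\E\,U(x)U(y)=e^{\beta^2L}-1-\beta^2L\le\beta^4\nu^2e^{\beta^2\nu} .
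\end{equation*}

Consider the orthonormal tensor Haar basis of $L^2(Q)$. Each of its elements $h$
has a dyadic box $J$ as its support. The function $Vh$ vanishes outside $J$ and
is bounded by $|J|^{1/2}$. By Lemma~\ref{lem:overlap},
\begin{equation*}
	\E\langle V^*U,h\rangle^2=\E\langle U,Vh\rangle^2
	\le C\beta^4|J|^2\max\{|J|,b^{-m}\} .
\end{equation*}
At most $C2^l(l+1)^{d-1}$ basis elements have $|J|=2^{-l}$. Let $\mathcal H$ be
spanned by those with $|J|\ge Mb^{-m}$, so that $\dim\mathcal H\le CN/M$. Let $v$
be the component of $-\beta^{-1}b^mV^*U$ orthogonal to $\mathcal H$. Then
\begin{equation*}
	\E\|v\|_2^2\le C\beta^2b^{2m}\cdot Mb^{-m}\sum_{2^l>b^m/M}2^{-l}(l+1)^{d-1}
	\le C\beta^2M^2(m+1)^{d-1}. \qedhere
\end{equation*}
\end{proof}

We combine this with the volume argument for hereditary discrepancy from
\cite{LSV86}, see also \cite{DNTT18}.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
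The upper estimate is the theorem of Nikolov quoted in the introduction. For the
lower estimate we may assume that $n$ is large. Put $\delta=\disc_d(n)$.

We choose the parameters in the following order. Take the least $m$ with
$N\ge C_1n$, where the constant $C_1$ is specified below. Then $N\asymp n$. Next
fix a constant $M$ for which Lemma~\ref{lem:repr} gives
$\dim\mathcal H\le n/4$. The number $\varepsilon$ is chosen last.

\emph{The points.} We have $K(x,x)\le Nb^{-m}=\sigma^2/\kappa$, and the mean of
$K(x,x)$ is $\sigma^2$. So the set where $K(x,x)\ge\sigma^2/2$ has measure at
least $\kappa/2$. Choose $t_1,\dots,t_n$ independently and uniformly from this
set. By \eqref{kernel}, Lemma~\ref{lem:repr} and Markov's inequality, there is a
choice of distinct points with
\begin{equation}\label{points}
	\sum_{i\ne j}K(t_i,t_j)^2\le\frac{Cn^2\sigma^4}{N},
	\qquad
	\E\sum_jv(t_j)^2\le Cn\beta^2M^2\sigma^2 .
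\end{equation}
By the first inequality, the off-diagonal part of the matrix $(K(t_i,t_j))$ has
at most $Cn^2/N$ eigenvalues of modulus greater than $\sigma^2/4$. We choose
$C_1$ so that this number is at most $n/4$. Consequently there is a subspace
$Z\subseteq\R^n$ of dimension $k\ge n/2$ such that every $z\in Z$ satisfies
\begin{equation}\label{Z}
	\sum_{i,j}z_iz_jK(t_i,t_j)\ge\frac{\sigma^2}4|z|^2
	\quad\text{and}\quad
	\sum_jz_jh(t_j)=0\ \text{ for all $h\in\mathcal H$.}
\end{equation}

\emph{A large convex set.} Let
\begin{equation*}
	\Omega=\Bigl\{z\in[-2,2]^n:
	\Bigl|\sum_jz_j\chi_x(t_j)\Bigr|\le2\delta\text{ for all $x\in Q$}\Bigr\}.
\end{equation*}
By \eqref{lsv}, the cube $[-1,1]^n$ is covered by $2^n$ translates of $\Omega$.
Hence $\vol(\Omega)\ge1$. The set $\Omega$ is convex and symmetric, so by the
Brunn--Minkowski inequality $\Omega\cap Z$ is the largest of its sections parallel
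to $Z$. The projection of $\Omega$ to $Z^\perp$ lies in a ball of radius
$2\sqrt n$. That ball has volume at most $e^{4\pi n}$, because
$\int e^{-\pi|y|^2}dy=1$ in every dimension. Thus
$\vol_k(\Omega\cap Z)\ge e^{-4\pi n}$, and (G3) gives $w(\Omega\cap Z)\ge cn$.
By (G2) and the first part of \eqref{Z},
\begin{equation}\label{below}
	\E\sup_{z\in\Omega\cap Z}\sum_jz_ju_\gamma(t_j)\ge c\,\sigma n ,
\end{equation}
where $c$ is an absolute constant.

\emph{Conclusion.} For $z\in\Omega\cap Z$, Lemma~\ref{lem:repr} and the second
part of \eqref{Z} give
\begin{align*}
	\sum_jz_ju_\gamma(t_j)
	&=\int_Qf(x)\sum_jz_j\chi_x(t_j)\,dx+\sum_jz_jv(t_j)\\
	&\le2\delta\|f\|_1+2\sqrt n\Bigl(\sum_jv(t_j)^2\Bigr)^{1/2}.
\end{align*}
Taking expectations and using \eqref{points} and \eqref{below}, we obtain
\begin{equation*}
	c\,\sigma n\le4\delta\beta^{-1}b^m+C\beta M\sigma n .
\end{equation*}
Since $\beta\le\varepsilon$, we can fix $\varepsilon$, depending only on $d$, so
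that the last term is at most half of the left-hand side. Then
\begin{equation*}
	\delta\ge c\,\beta\,\sigma\,nb^{-m}
	\asymp m^{1-d/2}\,m^{(d-1)/2}\,m^{d-1}=m^{d-1/2},
\end{equation*}
and $m\asymp\log n$.
\end{proof}

\end{document}
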